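\documentclass[11pt,letterpaper]{article}
\usepackage{amssymb,amsmath}
\usepackage[round]{natbib}

\newcommand{\Es}{\varepsilon_\mathrm{s}}
\newcommand{\Eo}{\varepsilon_0}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\yb}{\bar y}
\newcommand{\xb}{\bar x}
\newcommand{\Eqref}[1]{Eq.~\eqref{#1}}
\DeclareMathOperator{\Tr}{Tr}
\allowdisplaybreaks[3]

\begin{document}

\title{\textbf{\Large Absence of activation at zero temperature:\\
the real-time lifetime of a damped metastable state}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It has been proposed that the vacuum fluctuations of an environment
can drive a particle over a barrier at a rate exponentially larger
than the instanton rate. We decide the question for a cubic well
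coupled to an ohmic continuum of oscillators with a frequency cutoff,
the particle being absorbed after it escapes. We study the joint
evolution of system and environment, so that tunneling, dissipation
and noise are all kept exactly. In the limit of a high barrier we
prove that the survival probability stays close to one up to times
$\exp[(B-\epsilon)/\hbar]$ and is close to zero after times
$\exp[(B+\epsilon)/\hbar]$, where $B$ is the action of the dissipative
bounce. This holds at any damping and for every initial state whose
excitation energy is small compared with the barrier, including
factorized states. The proposed activation is therefore absent, and
the Caldeira--Leggett exponent follows from the real-time dynamics
without any assumption of equilibrium. The prefactor is not
determined.
\end{abstract}

\section{Introduction}

A particle in a metastable well can leave it in two ways. Noise can
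carry it over the barrier \citep{Kramers40}, or it can tunnel through.
Tunneling rates are usually computed in imaginary time, by assigning
an imaginary part to the energy of the false vacuum
\citep{Coleman77,CallanColeman77}. \citet{CL81,CL83} extended this
prescription to a particle coupled to a bath of oscillators. At zero
temperature they obtained a rate proportional to $e^{-B/\hbar}$, where
$B$ is the action of a bounce and grows with the damping. The same
exponent has been reached by a formal multidimensional WKB argument
\citep{Schmid86}. Neither calculation follows a given initial state in
time.

\citet{Arteaga03}, building on \citet{CRV01}, did follow the time
evolution, starting from a factorized state. They used the
weak-coupling master equation for the reduced Wigner function and
dropped its third-derivative term. For a cubic well of frequency
$\Omega_0$ and height $\Es$ they found the rate
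\begin{equation}\label{Activation}
  r\approx\frac{2\gamma\Es}{\Eo}\exp\left(-\frac{\Es}{\Eo}\right),
  \qquad \Eo=\frac{\hbar\Omega_0}{2},
\end{equation}
where $\gamma$ is the damping constant. At weak damping the instanton
exponent is $(18/5)\Es/\Eo$, so \Eqref{Activation} would dominate for
high barriers. They left open whether it survives when the omitted
term is restored. Later work with master equations supported the
effect. \citet{Antunes06} reported it in numerical solutions for a
double well. \citet{CV06} kept the tunneling term in a model with
constant transport coefficients, and found that activation dominates
when decoherence is fast. On the other hand, classical dynamics driven
by zero-point noise is known to give meaningful decay rates only in a
restricted range \citep{Eckern90}. An approximate master equation can
hardly settle the matter, since the effect is exponentially small and
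the neglected terms are only small as powers.

Rigorous results are available for finitely many degrees of freedom.
The width of the lowest shape resonance was obtained by \citet{HS86}
and \citet{FLM11}, and optimal lower bounds for excited resonances,
under a condition on the resonant state, by \citet{DM17}. These
estimates are for a fixed dimension, whereas an ohmic bath has
infinitely many modes and no spectral gap. In infinite dimensions,
\citet{Aida12} proved a one-sided bound on the level splitting of a
massive field with a double-well potential, and \citet{BDG19} obtained
sharp estimates for another double-well model. We know of no proof of
the decay exponent of the Caldeira--Leggett model.

The purpose of this paper is to give such a proof, with matching upper
and lower bounds. It goes beyond the earlier real-time treatments in
three respects. First, no master equation is used, so that there is no
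expansion in the coupling and no term is discarded. Second, the damping
is arbitrary, and the regime in which \Eqref{Activation} was derived is
included. Third, the initial state is restricted only by its energy.
It may be factorized, entangled or non-Gaussian, and it may contain
many quanta.

The paper is organized as follows. Section 2 defines the model and
states the result. In section 3 we introduce a finite set of collective
coordinates, bound the force that the remaining modes exert on them,
and study the geometry of the barrier. In section 4 we derive the two
bounds on the escape time. Section 5 compares the result with
\Eqref{Activation} and describes its limits.

\section{The open quantum system model}

We take a particle of mass $M$ in the potential
$V(x)=M\Omega_0^2x^2/2-\lambda x^3/6$, and choose units in which $M$,
$\Omega_0$ and the position of the barrier top are equal to one. Then
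\begin{equation}
  V(x)=\frac{x^2}{2}+v(x),\qquad v(x)=-\frac{x^3}{3},\qquad
  \hbar=\frac{\Eo}{3\Es},
\end{equation}
so that a high barrier corresponds to $\hbar\to0$. The Hamiltonian of
system and environment, with the usual frequency counterterm, is
$H=H_0+v(x)$, where
\begin{equation}\label{H0}
  H_0=\frac{p^2+x^2}{2}+\sum_j\left[\frac{p_j^2}{2}
  +\frac{\omega_j^2}{2}\Big(q_j-\frac{c_jx}{\omega_j^2}\Big)^2
  -\frac{\hbar\omega_j}{2}\right]-E_\mathrm{g}.
\end{equation}
The constant $E_\mathrm{g}\ge0$ makes the lowest energy of $H_0$ zero.
The oscillators form an ohmic continuum with an arbitrary fixed cutoff
$\Lambda$. That is, the spectral density
$I(\omega)=\sum_j(\pi c_j^2/2\omega_j)\delta(\omega-\omega_j)$ equals
$2\gamma\omega$ for $\omega<\Lambda$ and vanishes above $\Lambda$.

It is convenient to use the normal modes of $H_0$
\citep{Ullersma66}.\footnote{The change of modes is unitary also in
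the continuum. By \citet{NNS16}, a quadratic boson Hamiltonian with
number-conserving block $h>0$ and pair block $k$ is unitarily
equivalent to a free one, up to a constant, if $kh^{-1/2}$ and
$h^{-1/2}kh^{-1/2}$ are Hilbert--Schmidt and the latter has norm less
than one. Here $k$ has rank two. The norm condition holds because
$\sum c_j^2/\omega_j^2$ is finite, so that the coupled and uncoupled
quadratic potentials bound each other.} Let $\ud\mu(\nu)$ be the weight
of the modes of frequency $\nu$ in the coordinate $x$. It is the
probability measure determined by
\begin{equation}\label{G}
  G(\omega)\equiv\int\frac{\ud\mu(\nu)}{\nu^2+\omega^2}
  =\left[\omega^2+1+\frac{4\gamma}{\pi}|\omega|
  \arctan\frac{\Lambda}{|\omega|}\right]^{-1}.
\end{equation}
It is carried by a bounded interval $(0,\bar\nu]$, with $\bar\nu\ge1$,
and
\begin{equation}\label{Moments}
  \int\frac{\ud\mu}{\nu^2}=1,\qquad
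  \int\nu^2\ud\mu=1+\frac{4\gamma\Lambda}{\pi},\qquad
  \frac{\ud\mu}{\ud\nu}\simeq\frac{4\gamma}{\pi}\nu^2\quad(\nu\to0).
\end{equation}
On the Fock space over $L^2(\mu)$ we have
$H_0=\int\ud\mu\,\hbar\nu\,a^\dagger a$. For real functions
$\varphi(\nu)$ we write
\begin{equation}
  Q(\varphi)=\sqrt{\hbar/2}\,(a+a^\dagger)(\nu^{-1/2}\varphi),\qquad
  \Pi(\varphi)=i\sqrt{\hbar/2}\,(a^\dagger-a)(\nu^{1/2}\varphi),
\end{equation}
so that $x=Q(1)$.

The Euclidean action of Caldeira and Leggett is $\cQ/2-\cC/3$, with
\begin{equation}
  \cQ[x]=\int\frac{\ud\omega}{2\pi}\frac{|\tilde x(\omega)|^2}{G(\omega)},
  \qquad \cC[x]=\int\ud\tau\,x_+^3 .
\end{equation}
Here $x_+=\max(x,0)$, which makes no difference for a bounce, since a
bounce is positive. Maximizing over the amplitude of the path and
minimizing over its shape gives the bounce action,
\begin{equation}\label{B}
  B=\frac16\inf_x\frac{\cQ[x]^3}{\cC[x]^2}.
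\end{equation}
We take \Eqref{B} as the definition of $B$. It does not decrease with
$\gamma$, and it equals $6/5$ for $\gamma=0$.

Like \citet{Arteaga03}, we remove the particle once it has escaped. We
do so with an absorbing potential placed beyond the barrier,
\begin{equation}
  \cH=H-i\Gamma(x).
\end{equation}
We fix any $L>\sqrt{3B}$, and require that $\Gamma\ge0$ vanish for
$x\le L$ and be bounded away from zero for $x\ge L+1$. We keep
$v=-x^3/3$ for $|x|\le L+2$ and level it off further out, with $v\ge0$
for $x<0$. Both $v$ and $\Gamma^{1/2}$ are smooth, bounded together
with their derivatives, and independent of $\hbar$. They are otherwise
arbitrary. The survival probability of an initial state $\rho$ is the
non-increasing function
\begin{equation}
  P(t)=\Tr\big[e^{-it\cH/\hbar}\rho\,e^{it\cH^\dagger/\hbar}\big].
\end{equation}

Our only assumption on the initial state is
\begin{equation}\label{Initial}
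  \Tr(\rho H_0)\to0\qquad\text{as }\hbar\to0 .
\end{equation}
For a factorized state with the bath in its own vacuum, \Eqref{H0}
gives $\Tr(\rho H_0)\le\frac12\langle
p^2+(1+4\gamma\Lambda/\pi)x^2\rangle$. This is $O(\hbar)$ if the
particle starts in the ground state of the harmonic well, or in any
fixed excited level.

We shall prove the following. \emph{Let $\gamma>0$ be fixed, or let it
tend to zero with $\hbar$ in any manner, in which case $B=6/5$. Then,
for every family of states satisfying \Eqref{Initial} and every
$\epsilon>0$,}
\begin{equation}\label{Main}
  \lim_{\hbar\to0}P\big(e^{(B-\epsilon)/\hbar}\big)=1,\qquad
  \lim_{\hbar\to0}P\big(e^{(B+\epsilon)/\hbar}\big)=0 .
\end{equation}

\section{Configuration-space dynamics}

\subsection{Collective coordinates}

The coordinate $x$ alone does not tell how far tunneling has
progressed, because the bath is displaced along the way. We therefore
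divide $(0,\bar\nu]$ into $n$ intervals $I_k$ of width
$\Delta=\bar\nu/n$, discard those of zero weight, and define
\begin{equation}
  \mu_k=\mu(I_k),\qquad e_k=\frac{1_{I_k}}{\sqrt{\mu_k}},\qquad
  \frac{1}{\nu_k^2}=\frac{1}{\mu_k}\int_{I_k}\frac{\ud\mu}{\nu^2}.
\end{equation}
The operators $y_k=Q(e_k)$ and $\Pi_k=\Pi(e_k)$ are canonical pairs. A
state is thus a function of $y$ with values in the Hilbert space of all
the other modes, and $\Pi=-i\hbar\nabla$. No mode has been eliminated.
We have $x=\ell\cdot y$, where $\ell$ is the unit vector with
components $\sqrt{\mu_k}$. With $K=\mathrm{diag}(\nu_k^2)$ we set
\begin{equation}
  |y|_K^2=y\cdot Ky,\qquad U(y)=\tfrac12|y|_K^2+v(x).
\end{equation}
Since $\sum\mu_k\nu_k^{-2}=1$, we have $|x|\le|y|_K$. Hence $U\ge V(x)$
everywhere, and $U\ge|y|_K^2/6$ for $x\le1$.

The equations of motion for these variables are
\begin{equation}\label{Heis}
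  \frac i\hbar[H,\chi(y)]=\tfrac12(\Pi\cdot\nabla\chi+\nabla\chi\cdot\Pi),
  \qquad \frac i\hbar[H,\Pi]=-\nabla U-\xi ,
\end{equation}
where $\xi_k=Q\big((\nu^2-\nu_k^2)e_k\big)$ is the force due to the
other modes. This force is controlled by the energy. For a finite
orthonormal family $\varphi_i$, Bessel's inequality gives
\[
  H_0\ge\sum_i\hbar\,a^\dagger(\nu^{1/2}\varphi_i)\,a(\nu^{1/2}\varphi_i)
  \ge\tfrac12\sum_i\big[\Pi(\varphi_i)^2+Q(\nu\varphi_i)^2-\hbar\bar\nu\big].
\]
Each of the two sums of squares depends only on the span of the family,
which we take to be that of all the $e_k$, $\nu^{-1}e_k$ and $\nu e_k$.
In the first sum we use a basis containing the $e_k$. In the second we
use one containing the unit vectors $\nu_k\nu^{-1}e_k$ and the
normalized vectors $(\nu-\nu_k^2/\nu)e_k$, which are mutually
orthogonal by the definition of $\nu_k$. If $\kappa$ is an upper bound
for $\|(\nu-\nu_k^2/\nu)e_k\|^2=\|\nu e_k\|^2-\nu_k^2$, we obtain
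\begin{equation}\label{Energy}
  H\ \ge\ \tfrac12|\Pi|^2+U(y)+\frac{|\xi|^2}{2\kappa}
  -\tfrac32n\bar\nu\hbar .
\end{equation}
It follows that $y$, $\Pi$ and $\xi$ are bounded relative to
$H_0^{1/2}$, and that smooth cutoffs in $y$ preserve the domain of
$H_0$. Commutators are understood as quadratic forms on that domain.

We may take $\kappa=9\Delta^2$, because $\|\nu e_1\|\le\Delta$ and
$|\nu-\nu_k^2/\nu|\le3\Delta$ on the other intervals. By
\Eqref{Moments}, $\sum\mu_k\nu_k^{-3}=O(\ln n)$, so that
\begin{equation}\label{Small}
  \kappa\to0,\qquad \kappa n\Big(1+\sum_k\mu_k\nu_k^{-3}\Big)\to0
\end{equation}
as $n\to\infty$. Moreover, for $\Delta\le\nu_0$,
\begin{equation}\label{IR}
  \sum_{\nu_k\le\nu_0}\frac{\mu_k}{\nu_k^2}\le\phi(\nu_0)
  \equiv\int_0^{2\nu_0}\frac{\ud\mu}{\nu^2},
\end{equation}
and $\phi(\nu_0)\to0$ as $\nu_0\to0$. We shall always fix a small
$\kappa$ first and let $\hbar\to0$ afterwards.

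If $\gamma\to0$ with $\hbar$ we use a single interval instead. Then
$y=x$, $\nu_1=1$ and $U=V$, and
$\|\nu e_1\|^2-\nu_1^2=4\gamma\Lambda/\pi$ tends to zero. Any fixed
$\kappa>0$ is therefore admissible for small $\hbar$.
Equation~\eqref{Small} holds as $\kappa\to0$, and \Eqref{IR} holds with
$\phi=0$ for $\nu_0<1$. What follows covers both cases.

\subsection{The bounce and the width of the barrier}

In the rest of section 3 all constants are independent of $n$ and
$\kappa$. For paths $y(\tau)$ let
$\cQ_n=\int\ud\tau\,(|\dot y|^2+|y|_K^2)$, and define $S$ by
\begin{equation}\label{S}
  2S=\frac16\inf_y\frac{\cQ_n^3}{\cC^2}.
\end{equation}
Minimizing at fixed $x(\tau)$ reproduces \Eqref{B} with $G$ replaced by
$G_n=\sum\mu_k/(\nu_k^2+\omega^2)$. Jensen's inequality in the variable
$\nu^{-2}$ gives $G\le G_n\le(1+\omega^2)^{-1}$. For $\nu_0<1$, the
terms of $G_n$ with $\nu_k>\nu_0$ add up to at most
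$(1+\Delta/\nu_0)^2G$, and the others to at most
$\phi(\nu_0)/(1+\omega^2)\le\bar\nu^2\phi(\nu_0)G$. Thus $G_n/G\to1$
uniformly, and
\begin{equation}\label{StoB}
  6/5\le2S\le B,\qquad 2S\to B\quad\text{as }\kappa\to0 .
\end{equation}
In the single-interval case $2S=B=6/5$.

The infimum in \Eqref{S} is attained. Replacing each $y_k$ by the
symmetric decreasing rearrangement of $|y_k|$ does not increase $\cQ_n$
and does not decrease $\cC$, and symmetric decreasing functions bounded
in $H^1$ form a precompact set in $L^3$ \citep{LiebLoss}. We scale the
minimizer $\yb$ so that $\cQ_n=\cC=12S$. Then
$\xb=\ell\cdot\yb$ satisfies
$2\xb^2\le\int(\dot\xb^2+\xb^2)\le6B<2L^2$, and the Euler--Lagrange
equation is $\ddot\yb=\nabla U(\yb)$, or
\begin{equation}\label{Convolution}
  \yb_k(\tau)=\frac{\sqrt{\mu_k}}{2\nu_k}\int\ud\tau'\,
  e^{-\nu_k|\tau-\tau'|}\,\xb(\tau')^2 .
\end{equation}
Energy conservation gives $|\dot\yb|^2=2U(\yb)$. Hence
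$s(\tau)=\int_{-\infty}^\tau|\dot\yb|^2$ is the action accumulated up
to time $\tau$, and $s(0)=S$. Equation~\eqref{Convolution} and
monotonicity give, for $\tau<0$,
\begin{equation}\label{BounceBounds}
\begin{gathered}
  0\le\dot\yb_k\le\nu_k\yb_k,\qquad
  \yb_k\le\frac{3B\sqrt{\mu_k}}{\nu_k},\qquad
  \int\ud\tau\,\yb_k^2\le\frac{18B^2\mu_k}{\nu_k^3},\\
  |\yb(\tau)|_K^2\le\frac{3B}{|\tau|},\qquad
  |\yb(\tau)|^2\le9B^2\phi(\nu_0)+\frac{3B}{\nu_0^2|\tau|}.
\end{gathered}
\end{equation}
In particular $|\yb|$, $|\dot\yb|$ and $|\ddot\yb|$ are uniformly
bounded, $s\le\bar\nu|\yb|^2/2$, and
$|\dot\yb\cdot\zeta|\le|\yb|\,|\zeta|_K$ for any vector $\zeta$.

Let $d(y)$ be the distance from the origin in the metric with line
element $\sqrt{2U_+}\,|\ud y|$ \citep{Agmon82}, and let the exterior be
\[
  \Sigma=\{y\ne0:\ U\le0\}\cup\{x\ge L\}.
\]
Every point of $\Sigma$ has $x\ge3/2$. Consider a curve from the origin
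to its first point in $\Sigma$, and traverse it with
$|\dot y|^2=2U+\epsilon'$, where $\epsilon'>0$ is small. We form a
continuous family of paths by going out along the curve to a variable
point and returning. If $U=0$ at the end of the curve, we continue the
family by waiting there for a variable time. All these paths have
action $\int(|\dot y|^2/2+U)$ at most twice the length of the curve,
up to an error that vanishes with $\epsilon'$.

Along the family $\cQ_n$ starts from zero and passes through the value
$12S$. Indeed, either it grows without bound during the wait, or the
curve ends at $x=L$ and $\cQ_n\ge2L^2>12S$. At that value \Eqref{S}
gives $\cC\le12S$, so the action is at least $\cQ_n/2-\cC/3\ge2S$. We
conclude that
\begin{equation}\label{Width}
  d\ge S\qquad\text{on }\Sigma .
\end{equation}

\subsection{The exit region}

Let $F=-\nabla U$, and consider the compact set
\[
  \cO=\{U\le1/12,\ 1\le x\le L+1\}.
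\]
On it $|y|_K$ is uniformly bounded, and $V(x)\le1/12$ implies
$x^2-x\ge1/2$. Define a vector $f$ by $f_k=\sqrt{\mu_k}/\nu_k^2$ for
$\nu_k>\nu_0$ and $f_k=0$ otherwise. By \Eqref{IR},
\[
  f\cdot F\ge x^2-x-\sqrt{\phi(\nu_0)}\,|y|_K-\phi(\nu_0)\,x^2 .
\]
Fixing $\nu_0$ small, we find a constant $C_0\ge1$ such that on $\cO$
\begin{equation}\label{Drift}
  f\cdot F\ge\tfrac14,\qquad
  |f|,\ |F|,\ |f\cdot y|,\ |U|,\ \|U''\|\ \le C_0 .
\end{equation}
Thus the force always has a positive component along one fixed
direction. A straight line in that direction from a point of $\cO$
reaches $\Sigma$ within a Euclidean distance $4C_0U_+$, so
\Eqref{Width} gives
\begin{equation}\label{Collar}
  d\ge S-C\,U_+^{3/2}\qquad\text{on }\cO .
\end{equation}

We also need a lower bound on $d$ near the bounce. Put
\begin{equation}\label{Phi0}
  \zeta=y-\yb(\tau),\qquad
  \Phi_0(\tau,y)=s(\tau)+\dot\yb(\tau)\cdot\zeta .
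\end{equation}
At the turning point $U(\yb(0))=0$ and $3/2\le\xb(0)<L$. For small
$\tau_1$ and $-\tau_1\le\tau\le0$, a ball of fixed radius in the norm
$|\cdot|_K$ around $\yb(\tau)$ therefore lies in $\cO$. On this
interval \Eqref{Drift} gives $f\cdot\dot\yb\ge|\tau|/4$, so that
$S-s(\tau)\ge c|\tau|^3$ with $c>0$.

Now fix such a $\tau_1$ and any $T>0$. For $-T-2\le\tau\le-\tau_1$ and
$|\zeta|_K\le\varrho$, with $\varrho$ small, consider the paths
\[
  y_\alpha(\tau')=\yb(\tau')+\zeta+\alpha\,(1-\tau'/\tau)f,\qquad
  \tau\le\tau'\le0,
\]
which start at $y$. For $\tau'\ge-\tau_1/2$ we have
$\partial_\alpha U(y_\alpha)\le-1/8$. Hence there is an
$\alpha=O(|\zeta|_K)$ for which the minimum of $U(y_\alpha)$ over these
times is exactly zero. At earlier times $U(y_\alpha)$ cannot be
negative. If it were, $\yb(\tau')$ would lie in $\cO$ with
$U\le C\varrho$, and \Eqref{Collar} would give
$s(\tau')\ge d(\yb(\tau'))\ge S-C\varrho^{3/2}$, which is false for
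small $\varrho$.

This path meets $\Sigma$ and has $U\ge0$ throughout, so its length is
at most its action. Since $\yb$ solves the equation of motion and
$\dot\yb(0)=0$, the action is
$S-s(\tau)-\dot\yb(\tau)\cdot\zeta+O(|\zeta|_K^2)$. The triangle
inequality and \Eqref{Width} then yield
\begin{equation}\label{Tangent}
  \min(d,S)\ge\Phi_0-C_1|\zeta|_K^2\qquad
  (-T-2\le\tau\le-\tau_1,\ \ |\zeta|_K\le\varrho),
\end{equation}
where $C_1$ and $\varrho$ depend on $T$ and $\tau_1$ but not on $n$ or
$\kappa$.

\section{The escape time}

\subsection{Resolvent and energy estimates}

In sections 4.1 to 4.3 the parameter $\kappa$ is small and fixed, and
constants may depend on it but not on $\hbar$.

It suffices to prove \Eqref{Main} for pure states $\psi$, by Markov's
inequality applied to a decomposition of $\rho$. We project $\psi$ on
$H_0\le\langle H_0\rangle^{1/2}$, multiply it by a fixed smooth cutoff
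equal to one near $y=0$, and normalize. By Eqs.~\eqref{Initial} and
\eqref{Energy} this changes $\psi$ by $o(1)$, and hence $P(t)$ by
$o(1)$ uniformly in $t$. Using also \Eqref{Heis}, we may therefore
assume that $\psi$ is supported in any given neighborhood of $y=0$ and
that $\|\cH\psi\|\to0$.

Let $z=E+i\sigma$ and $\cR=(\cH-z)^{-1}$, and define
$\bar P=(2\sigma/\hbar)\int_0^\infty\ud t'\,e^{-2\sigma t'/\hbar}P(t')$.
As in \citet{Kato66}, Plancherel's theorem gives
\begin{equation}\label{Plancherel}
  \bar P=\frac\sigma\pi\int\ud E\,\|\cR\psi\|^2,\qquad
  1-\bar P=\frac1\pi\int\ud E\,\|\Gamma^{1/2}\cR\psi\|^2 .
\end{equation}
Both expressions are at most one for any unit vector. We take
$\sigma=\hbar/t$. Since $P$ is monotone, $(1-e^{-2})P(t)\le\bar P$ and
$e^{-2}[1-P(t)]\le1-\bar P$, so it is enough to find the limit of
$\bar P$.

Put $\delta=\|\cH\psi\|^{1/2}+\hbar$. The identity
$\cR\psi=(\cR\cH\psi-\psi)/z$, together with $\Gamma\psi=0$, shows that
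the range $|E|>\delta$ contributes at most
$C(\sigma/\delta+\|\cH\psi\|^2/\delta^2)$ to either integral. This
tends to zero for the exponentially long times of \Eqref{Main}. From
now on we consider only $|E|\le\delta$ and $0<\sigma\le\delta$, so that
$z\to0$ with $\hbar$.

For a vector $u$ we write $g=(\cH-z)u$. The imaginary part of
$\langle u,g\rangle$ gives
\begin{equation}\label{Imag}
  \sigma\|u\|^2+\|\Gamma^{1/2}u\|^2\le\|u\|\,\|g\| .
\end{equation}
For a real, bounded, Lipschitz function $\chi(y)$, the real part of
$\langle\chi^2u,g\rangle$ and Eqs.~\eqref{Heis} and \eqref{Energy} give
\begin{equation}\label{Local}
  \tfrac12\|\Pi\chi u\|^2+\frac{\|\xi\chi u\|^2}{2\kappa}
  +\langle\chi u,[U-o(1)]\chi u\rangle
  \le\|\chi u\|\,\|\chi g\|+\frac{\hbar^2}{2}\big\||\nabla\chi|u\big\|^2 .
\end{equation}

\subsection{Escape time: lower bound}

We first show, by a positive commutator argument, that nothing is
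trapped outside the well. Suppose that, along a sequence $\hbar\to0$,
there are unit vectors $u$ which vanish in a fixed neighborhood of
$y=0$ and have $\|g\|=o(\hbar)$. By \Eqref{Imag}, $\sigma$ and
$\|\Gamma^{1/2}u\|^2$ are $o(\hbar)$. We use \Eqref{Local} three times.
With $\chi=1$ it shows that $\Pi u$ and $yu$ are bounded and that
$\|\xi u\|^2\le2\kappa\sup|v|+o(1)$. With $\chi=\Gamma^{1/2}$ it gives
$\|\Pi\Gamma^{1/2}u\|^2=o(\hbar)$. With $\chi$ supported where $U$
exceeds a positive constant it gives $\|\chi u\|\to0$. The distribution
of $y$ therefore concentrates on $\cO$.

Now $(H-E)u=g+i(\Gamma+\sigma)u$, and these bounds imply
\[
  \big|\langle u,\tfrac i\hbar[H,f\cdot\Pi]u\rangle\big|
  \le\tfrac2\hbar\big|\langle f\cdot\Pi u,(H-E)u\rangle\big|\to0 .
\]
By Eqs.~\eqref{Heis} and \eqref{Drift}, however, the same expectation
value is at least $1/4-C_0(2\kappa\sup|v|)^{1/2}-o(1)$, which is
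positive for small $\kappa$. No such sequence exists, and so, for small
$\hbar$,
\begin{equation}\label{Nontrap}
  \|u\|\le C\hbar^{-1}\|(\cH-z)u\|
\end{equation}
for all $u$ vanishing in that neighborhood.

Next we include the barrier. For small $a>0$ define
\[
  \Phi_a=(1-a)\big[\min(d,S-4a)-2a\big]_+ .
\]
This function vanishes near the origin, equals $S_a=(1-a)(S-6a)$ on
$\Sigma$, and obeys $|\nabla\Phi_a|^2\le2(1-a)^2U_+$. For arbitrary $u$
put $w=e^{\Phi_a/\hbar}u$ and $g_a=e^{\Phi_a/\hbar}g$. Let $\chi_1$ be
a cutoff equal to one for $2a\le d\le S-2a$ and supported in
$a\le d\le S-a$. The latter set is compact, and $U$ is strictly
positive on it by \Eqref{Width}. We apply \Eqref{Local} with
$\chi=\chi_1e^{\Phi_a/\hbar}$. Since
$\frac12|\chi_1\nabla\Phi_a+\hbar\nabla\chi_1|^2\le(1-a)U\chi_1^2+C\hbar^2$,
we get
\[
  \|\chi_1w\|+\|\Pi\chi_1w\|\le C\big(\hbar\|w\|+\|g_a\|\big).
\]
Let $\chi_2$ be smooth, equal to zero for $d\le S-7a/2$ and to one for
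$d\ge S-5a/2$. On its support $\Phi_a$ is constant, and where it varies
$\chi_1=1$. The last bound and \Eqref{Heis} then give
$\|(\cH-z)\chi_2w\|\le C(\hbar^2\|w\|+\|g_a\|)$, so that by
\Eqref{Nontrap}
\[
  \|\chi_2w\|\le C\big(\hbar\|w\|+\hbar^{-1}\|g_a\|\big).
\]
We insert both bounds in $\|w\|\le\|u\|+\|\chi_1w\|+\|\chi_2w\|$ and
absorb the terms $\hbar\|w\|$. The result is
\begin{equation}\label{Weighted}
  \|e^{\Phi_a/\hbar}u\|\le C\|u\|
  +C\hbar^{-1}\|e^{\Phi_a/\hbar}(\cH-z)u\| .
\end{equation}

Finally we take $u=\cR\psi$, with $\psi$ supported where $\Phi_a=0$.
Then $\|\Gamma^{1/2}\cR\psi\|\le Ce^{-S_a/\hbar}(\|\cR\psi\|+\hbar^{-1})$,
and \Eqref{Plancherel} gives
\begin{equation}\label{Lower}
  1-P(t)\le C\,(t/\hbar+\hbar^{-2})\,e^{-2S_a/\hbar}+o(1).
\end{equation}
By \Eqref{StoB} we can choose $\kappa$ and $a$ so that
$2S_a>B-\epsilon$. This proves the first limit in \Eqref{Main}.

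\subsection{A local condition on long-lived states}

For the second limit we must rule out states that live much longer than
$e^{B/\hbar}$. Suppose that for some $\epsilon>0$, along a sequence
$\hbar\to0$, there are unit vectors $u$ with
\begin{equation}\label{Absurd}
  \|(\cH-z)u\|\le e^{-(B+2\epsilon)/\hbar}.
\end{equation}
By \Eqref{Imag}, both $\|\Gamma^{1/2}u\|$ and $\|(H-E)u\|$ are then
$O(e^{-(S+\epsilon)/\hbar})$.

We measure the local size of $u$ by a function $J(y)$. Pass to a
subsequence along which $-\hbar\ln\|1_Au\|$ converges in $[0,\infty]$
for every open ball $A$ with rational center and radius. Let $J(y)$ be
the supremum of these limits over the balls containing $y$. It is lower
semicontinuous. For continuous $\Phi$, a finite covering shows that
$\limsup\hbar\ln\|1_Ae^{\Phi/\hbar}u\|\le\max_A(\Phi-J)$ if $A$ is
compact, while the lower limit is at least $\sup_A(\Phi-J)$ if $A$ is
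open. The right-hand side of \Eqref{Weighted} is bounded for every $a$,
so $u$ concentrates at the origin and
\begin{equation}\label{Apriori}
  J(0)=0,\qquad J\ge\min(d,S),\qquad
  J\ge S+\epsilon\ \text{ where }\Gamma>0 .
\end{equation}

We shall contradict the last of these relations by showing that $u$
cannot fall off too fast. The tool is a Carleman estimate
\citep{Hormander63}. Such estimates have been used for resonance widths
in finite dimension \citep{Burq98,DM17,MS18}. We apply ours at points
of contact, as in the theory of viscosity solutions \citep{CrandallLions83}.

For a $C^2$ function $\Phi(\tau,y)$, where $\tau$ is an auxiliary
parameter, define
\begin{equation}
  m=\partial_\tau\Phi+\tfrac12|\nabla\Phi|^2-U,\qquad
  D=\partial_\tau+\nabla\Phi\cdot\nabla .
\end{equation}
Suppose that $\Phi-J$ has a local maximum in $(\tau,y)$ at a point where
$J<S+\epsilon$, and that the Hessian in $y$ satisfies $\Phi''\ge-k$
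there, with $k\ge0$. We claim that at this point
\begin{equation}\label{Contact}
  m\ge0,\qquad Dm\le2km+\sqrt{2\kappa m}\,|\nabla\Phi| .
\end{equation}

To prove it we may take $\Phi$ quadratic and the maximum strict:
replace $\Phi$ by its Taylor polynomial minus a small multiple of the
squared distance, and remove that multiple at the end. Let
$\chi(\tau,y)$ be a smooth cutoff of small support, equal to one near
the point, and let $w$ be $\chi e^{\Phi/\hbar}u$ normalized so that
$\int\ud\tau\|w\|^2=1$. Then $w$ concentrates at the point. With
$X=\frac12(\nabla\Phi\cdot\Pi+\Pi\cdot\nabla\Phi)$, the two vectors
\begin{equation}\label{Two}
  \big(H-E-\tfrac12|\nabla\Phi|^2+iX\big)w,\qquad
  (\hbar\partial_\tau-\partial_\tau\Phi)w
\end{equation}
are exponentially small. Indeed, the first operator is
$e^{\Phi/\hbar}(H-E)e^{-\Phi/\hbar}$. The term containing $(H-E)u$ is
small because $J<S+\epsilon$. The terms containing derivatives of
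$\chi$ are small because the maximum is strict; in them $\Pi u$ is
bounded on small balls by means of \Eqref{Local}.

At the maximum $\partial_\tau\Phi=0$. Taking the real part of the
scalar product of $w$ with the first vector and using \Eqref{Energy},
we find
\begin{equation}\label{Budget}
  \limsup\Big(\tfrac12\|\Pi w\|^2+\frac{\|\xi w\|^2}{2\kappa}\Big)\le m,
\end{equation}
where the norms now include the integral over $\tau$. In particular
$m\ge0$. The sum of the two vectors in \Eqref{Two} is $(A_1+iA_2)w$,
with the symmetric operators $A_1=H-E-U-m$ and
$A_2=X-i\hbar\partial_\tau$. Its squared norm is at least
$\langle w,i[A_1,A_2]w\rangle$, and by \Eqref{Heis}
\[
  \frac i\hbar[A_1,A_2]=Dm+\Pi\cdot\Phi''\Pi-\xi\cdot\nabla\Phi .
\]
The expectation value of this operator is therefore at most $o(1)$.
Bounding its last two terms by \Eqref{Budget} gives \Eqref{Contact}.

\subsection{Escape time: upper bound}

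We now apply \Eqref{Contact} in the well, under the barrier and in the
exit region, in that order. The infinitely many other modes enter only
through $\kappa$. All constants in this subsection are independent of
$n$ and $\kappa$, and $\kappa$ is chosen last. For the function
$\Phi_0$ of \Eqref{Phi0} one has $D\zeta=0$, and the corresponding $m$
is
\begin{equation}\label{m0}
  m_0=-\tfrac12|\zeta|_K^2+\xb\,(\ell\cdot\zeta)^2+\tfrac13(\ell\cdot\zeta)^3,
  \qquad Dm_0=\dot\xb\,(\ell\cdot\zeta)^2\ge0
\end{equation}
for $\tau<0$.

\paragraph{In the well.}
On the surface $|y|_K=1/4$ we have $J\ge c_0\equiv1/(64\bar\nu)$, by
$U\ge|y|_K^2/6$ and \Eqref{Apriori}. By \Eqref{BounceBounds} we can fix
$T\ge1$ so that, for small $\kappa$, we have $|\yb|_K\le1/4$ and
$|\Phi_0|\le c_0/2$ throughout the region $\tau\le-T$, $|y|_K\le1/4$.
In that region $m_0\le-|\zeta|_K^2/4$. We use the function
\[
  \Phi=\Phi_0+\beta(\tau)-(\tau+T+1)_+^3,\qquad
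  \dot\beta=\frac\kappa2\Big(\sum_k\yb_k+\frac1{|\tau|}\Big)^2,\quad
  \beta(-\infty)=0 .
\]
Since $\dot\beta\le\kappa(n|\yb|^2+\tau^{-2})$, Eqs.~\eqref{Small} and
\eqref{BounceBounds} show that $\beta$ and $\dot\beta$ tend to zero
uniformly with $\kappa$.

The difference $\Phi-J$ is negative for $|y|_K=1/4$ and for $\tau=-T$,
and its upper limit as $\tau\to-\infty$ is not positive. It is positive
at $y=0$ for large $|\tau|$, because $\beta\ge\kappa/(2|\tau|)$ while
$\Phi_0\ge-\bar\nu|\yb|^2$, and the monotone integrable function
$|\yb|^2$ is $o(1/|\tau|)$. So $\Phi-J$ has a positive interior maximum,
at which $J<c_0$.

If this maximum had $\tau\le-T-1$, Eqs.~\eqref{Contact} and \eqref{m0}
with $k=0$ would give $\ddot\beta\le(2\kappa\dot\beta)^{1/2}|\dot\yb|$.
But $\ddot\beta=(2\kappa\dot\beta)^{1/2}(\sum_k\dot\yb_k+\tau^{-2})$,
which is strictly larger. The maximum therefore has $-T-1<\tau<-T$.
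Using $m\ge0$, we have found a point with
\begin{equation}\label{Start}
  -T-1<\tau<-T,\qquad |\zeta|_K^2\le4\dot\beta,\qquad J\le\Phi_0+\beta .
\end{equation}

\paragraph{Under the barrier.}
On the region of \Eqref{Tangent} we use
\[
  \Phi=\Phi_0-\tfrac12R|\zeta|_K^2+\beta_1,\qquad R=2C_1+2,\qquad
  \beta_1=\eta\,e^{N(\tau+T+2)},
\]
with $N\ge1$. By \Eqref{Start} we can choose $\eta\ge\kappa$, tending
to zero with $\kappa$, such that $\Phi-J\ge\beta_1-\eta>\eta$ at the
point just found. On the other hand, Eqs.~\eqref{Tangent} and
\eqref{Apriori} give $\Phi-J\le\beta_1-|\zeta|_K^2$. The maximum of
$\Phi-J$ thus has $\tau>-T-2$ and $|\zeta|_K^2\le\beta_1$. For small
$\kappa$ it also has $|\zeta|_K<\varrho$ and
$J\le\Phi\le S+C\beta_1^{1/2}<S+\epsilon$.

For this function $m=N\beta_1+m_0+R^2|K\zeta|^2/2$ and $D\zeta=-RK\zeta$.
At the maximum, therefore, $m\le(N+C)\beta_1$ and
$Dm\ge(N^2-C)\beta_1$. If the maximum were interior, \Eqref{Contact}
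with $k=R\bar\nu^2$ and $\kappa\le\beta_1$ would give $N^2\le C(N+1)$.
We fix $N$ large enough to exclude this, and the maximum must lie at
$\tau=-\tau_1$.

Recall that $U(\yb(-\tau_1))\le C\tau_1^2$. Given any $\eta'>0$, we
choose first $\tau_1$ and then $\kappa$ small, and obtain a point
$y_*$ with
\begin{equation}\label{Arrive}
  y_*\in\cO,\qquad U(y_*)\le\eta',\qquad J(y_*)\le S+\eta' .
\end{equation}

\paragraph{In the exit region.}
Write $Z=-U$ and $Y=f\cdot y$. We take $\Phi=\theta\Psi$, independent
of $\tau$, where $\theta>0$ is small and
\[
  \Psi=e^{N_1Y}h(Z),\qquad h(Z)=Z\exp\big(bN_1Z_+^{3/4}\big),\qquad
  b=\frac{1}{24C_0^2}.
\]
If $\Psi''\ge-k$ with $k$ bounded, \Eqref{Contact} requires
\begin{equation}\label{Convex}
  F\cdot\nabla\Psi-2kZ\le C(\theta^2+\sqrt\kappa).
\end{equation}
Let $c_1=1/(192C_0^4)$, and note that $|F|\ge1/(4C_0)$ by
\Eqref{Drift}. We check that, for a large fixed $N_1$, the left-hand
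side of \Eqref{Convex} has a positive lower bound at all points of
$\cO$ with $N_1Z\ge-c_1$. There are three cases.

If $N_1Z\ge c_1$, put $q=h'/h=Z^{-1}+\frac34bN_1Z^{-1/4}$. Since
$\Psi''\ge\Psi(\ln\Psi)''$, we may take $k=\Psi(|q'||F|^2+C_0q)$. The
left-hand side is then at least
\[
  \Psi\left[\tfrac14N_1+\big(\tfrac38bN_1Z^{-1/4}-Z^{-1}\big)|F|^2
  -2C_0Zq\right]\ge\tfrac18N_1\Psi ,
\]
provided $N_1\ge32C_0$ and $bc_1^{3/4}N_1^{1/4}\ge8/3$. We fix $N_1$ in
this way.

If $0<N_1Z<c_1$, we use $h\ge0$, $h'\ge1$ and $h''\ge0$ to take
$k=3C_0^2N_1e^{N_1Y}h'$. The left-hand side is at least
$e^{N_1Y}h'(|F|^2-6C_0^2c_1)\ge e^{N_1Y}/(32C_0^2)$.

If $-c_1\le N_1Z\le0$, we replace $\Psi$ by the smooth function
$Ze^{N_1Y}$. It lies below $\Psi$ and agrees with it at the point, so
a maximum remains a maximum. Now $-2kZ\ge0$, and the left-hand side is
at least $e^{N_1Y}(|F|^2-C_0^2c_1)\ge e^{N_1Y}/(32C_0^2)$.

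We can thus fix $\theta$ so small that \Eqref{Convex} fails at all
these points for small $\kappa$, and that $\theta|\Psi|<\epsilon/2$ on
$\cO$. Next we fix a small $U_0>0$, with $N_1U_0\le c_1$, such that on
the surface $U=U_0$ in $\cO$, by Eqs.~\eqref{Collar} and \eqref{Apriori},
\[
  \theta\Psi-J\le-S-\theta e^{-N_1C_0}U_0+CU_0^{3/2}\equiv-S-c_2,
  \qquad c_2>0 .
\]
By \Eqref{Arrive} with $\eta'$ small, the maximum of $\theta\Psi-J$
over the compact set $\cO\cap\{U\le U_0\}$ exceeds
$-S-\min(c_2,\epsilon/2)$. It is therefore not attained at $U=U_0$, and
where it is attained $J<S+\epsilon$. This excludes $x=L+1$ by
\Eqref{Apriori}, and $\cO$ contains no point with $x=1$. The maximum is
interior, so \Eqref{Convex} must hold there. This is a contradiction.

\medskip
No sequence satisfying \Eqref{Absurd} exists. Hence
$\|\cR\|\le\mathcal M\equiv e^{(B+2\epsilon)/\hbar}$ for small $\hbar$,
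whenever $|E|\le\delta$ and $0<\sigma\le\delta$. Take $t=\mathcal M$.
The resolvent identity gives
$\|\cR(E+i\sigma)\psi\|\le2\|\cR(E+i/\mathcal M)\psi\|$. By
\Eqref{Plancherel}, the square of the last norm has integral at most
$\pi\mathcal M$, so that
\begin{equation}
  \bar P\le4\sigma\mathcal M+o(1)=4\hbar+o(1).
\end{equation}
Since $\epsilon$ was arbitrary, this proves the second limit in
\Eqref{Main}.

\section{Discussion}

Let $t_{1/2}$ be the time at which the survival probability reaches one
half. Restoring units, \Eqref{Main} says that for $\Es/\Eo\to\infty$
\begin{equation}\label{HalfLife}
  \ln(\Omega_0t_{1/2})=\big[3B+o(1)\big]\frac{\Es}{\Eo},\qquad
  3B\ge\frac{18}{5},
\end{equation}
where $B$ is the function of $\gamma/\Omega_0$ and $\Lambda/\Omega_0$
defined by \Eqref{B}. The exponent does not depend on the absorber or
on the initial state. It depends little on a large cutoff: if
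$B_\infty$ is the strictly ohmic bounce action, \Eqref{G} gives
$(1+4\gamma/\pi\Lambda)^{-3}B_\infty\le B\le B_\infty$.

Equation~\eqref{Activation} was derived for
$\gamma/\Omega_0\lesssim\Eo/\Es\ll1$ and a factorized initial state.
Both conditions are covered here. If $\gamma/\Omega_0$ vanishes as a
power of $\Eo/\Es$, that equation predicts a coefficient $1$ in
\Eqref{HalfLife}, whereas the true coefficient is $18/5$. It
overestimates the decay rate by a factor $\exp[(13/5+o(1))\Es/\Eo]$.
This answers the question left open by \citet{Arteaga03}: when
tunneling and the fluctuations of the environment are treated together,
the activation-like effect disappears. At no value of the damping does
the environment reduce the exponent below that of the isolated system.

The origin of the discrepancy can be understood as follows, although
this interpretation plays no part in the proof. The Fokker--Planck
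equation behind \Eqref{Activation} has the stationary solution
$e^{-\varepsilon/\Eo}$, where $\varepsilon$ is the classical energy of
the particle. This is the Wigner function of the harmonic ground state,
and the noise serves to maintain its width against the friction. Once
the third-derivative term is dropped, the tail of this function is
treated as a population of particles with enough energy to cross the
barrier. In the full theory the total energy is conserved until the
particle is absorbed, and a bath in its ground state has none to give.
Equation~\eqref{Energy} is the form in which we have used this fact.
The argument does not apply to driven oscillators, where the drive
supplies energy and activation at zero temperature does occur
\citep{MarthalerDykman06}.

The ohmic form of the spectrum entered only through the bounded support
of $\mu$ and \Eqref{Small}. The latter holds whenever the density of
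$\mu$ near zero is comparable to $\nu^{1+s}$ with $s>0$, which is its
behavior for sub-ohmic and super-ohmic baths with
$I(\omega)\propto\omega^s$. Equation~\eqref{Main} extends to those cases,
with the corresponding $G$ in \Eqref{B}.

Finally, the result has three limits. It is asymptotic in the barrier
height and gives only the exponent, so we have obtained neither the
prefactor nor an exponential law for $P(t)$. The absorber must be placed
beyond the reach of the bounce, as the condition $L>\sqrt{3B}$ ensures.
And the cutoff is held fixed while the barrier is raised. A factorized
state carries an excess energy that grows with $\gamma\Lambda$, and if
this is comparable to $\Es$, \Eqref{Initial} fails and our bounds do not
exclude a prompt escape. Such an escape would draw on the energy spent
in preparing the state.

\end{document}
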